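\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vp}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Stable dimensions of folded basic sets]{Stable dimensions of folded basic sets: integrability and exact overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a saddle basic set, free of critical points, of a real-analytic surface map which need not be invertible. Let $t_1$ be the zero of the pressure of the stable potential. We prove that every stable slice of $\Lambda$ has Hausdorff and box dimension $\min\{1,t_1\}$, unless the unstable manifolds are locally leaves of an analytic foliation and are folded exactly onto themselves. No transversality, separation or genericity is assumed. This is the exact overlaps principle for analytic hyperbolic surface endomorphisms. It follows that a hyperbolic attractor of such a map either is a finite union of closed curves or has Hausdorff dimension $\min\{2,1+t_1\}$. Two examples conclude the paper.
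\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification:} 37C45, 37D20, 37D35, 28A80.

\noindent\textbf{Keywords:} Hyperbolic endomorphisms; stable dimension; exact overlaps; entropy; analytic foliations.

\section{Introduction and statement of results.}

We study how folding affects the dimension of a saddle set. Let $\Lambda$ be a compact subset of a real-analytic surface $M$, and let $f$ be a real-analytic map from a neighbourhood of $\Lambda$ to $M$, with $f(\Lambda)=\Lambda$ and with no critical point in $\Lambda$. We write $\hat f$ for the lift of $f$ to the space $\hat\Lambda$ of prehistories $\hat x=(x,x_{-1},\dots)$ in $\Lambda$. Throughout, $\Lambda$ is a \emph{basic set of saddle type}. That is, $f|_\Lambda$ is topologically transitive, every full orbit which stays close enough to $\Lambda$ lies in $\Lambda$, and there is a hyperbolic splitting $E^s_x\oplus E^u_{\hat x}$ into lines over $\hat\Lambda$. Thus $f$ is c-hyperbolic in the sense of Mihailescu and Stratmann \cite{MS}.

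For a small $r>0$, let $\delta^s(x)$ and $\beta^s(x)$ be the Hausdorff and the upper box dimension of $W^s_r(x)\cap\Lambda$. Let $t_1$ be the zero of the pressure function $t\mapsto P(t\log|Df_s|)$, where $Df_s=Df|_{E^s}$. The natural covers give
\[
\delta^s(x)\le\beta^s(x)\le\min\{1,t_1\}.
\]
For diffeomorphisms these are equalities \cite{MM}. For endomorphisms, points may have several preimages in $\Lambda$, and $\delta^s$ may be smaller. The estimates of \cite{MU,MS} bound $\delta^s$ in terms of the number of these preimages. They leave open for which maps the dimension really drops. We show that this happens only in a very rigid situation.

Let $p\in\Lambda$ be periodic, with periodic prehistory $\hat p$.
\begin{itemize}
\item We call $f$ \emph{integrable at $p$} if there is a real-analytic function $Y$ near $p$, with $dY\ne0$, such that for all $\hat x\in\hat\Lambda$ close to $\hat p$ the part of $W^u_r(\hat x)$ near $p$ is a level curve of $Y$.
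\item We say that $f$ has an \emph{exact overlap at $p$} if there are $n\ge1$ and distinct points $z,z'\in W^u_r(\hat p)\cap\Lambda$ with $f^n(z)=f^n(z')\in W^s_r(p)$ and with the following property. The local diffeomorphism $\varphi$ defined by $f^n\circ\varphi=f^n$ and $\varphi(z)=z'$ maps the part of $W^u_r(\hat x)$ near $z$ into $W^u_r(\hat x)$, for all $\hat x$ close to $\hat p$.
\end{itemize}
So an exact overlap means that each of these unstable manifolds contains two disjoint arcs with the same image under $f^n$. Our main results are as follows.

\begin{thm}\label{int}
If $\delta^s(x)<\min\{1,t_1\}$ for some $x\in\Lambda$, then $f$ is integrable at every periodic point of $\Lambda$.
\end{thm}

\begin{thm}\label{ov}
If $\delta^s(x)<\min\{1,t_1\}$ for some $x\in\Lambda$, then $f$ has an exact overlap at every periodic point of $\Lambda$.
\end{thm}

The difficulty is that the unstable manifolds of different prehistories may cross, be tangent, or coincide. Even when they form a lamination, its holonomy is in general far from analytic. There is thus no iterated function system on a stable slice to start from. Theorem \ref{int} produces one, and Theorem \ref{ov} is deduced from it. The converse direction is elementary.

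\begin{pro}\label{conv}
If $f$ has an exact overlap at every periodic point of $\Lambda$, then $\beta^s(x)<t_1$ for all $x\in\Lambda$.
\end{pro}

Hence, for $t_1\le1$, the equality $\delta^s(x)=t_1$ holds if and only if some periodic point has no exact overlap. This equality is the hypothesis of \cite[Corollary 1]{MS}. We also obtain the formula of \cite{MM} for non-invertible maps. Recall from \cite{Mi} that $\delta^u=\dim_H(W^u_r(\hat x)\cap\Lambda)$ is the zero of the unstable pressure function, for every $\hat x$.

\begin{cor}\label{dim}
Suppose that at some periodic point $f$ is not integrable, or has no exact overlap. Then $\delta^s(x)=\beta^s(x)=\min\{1,t_1\}$ for all $x\in\Lambda$, and
\[
\dim_H\Lambda=\overline{\dim}_B\Lambda=\delta^u+\min\{1,t_1\}.
\]
\end{cor}

\begin{cor}\label{att}
Suppose that $\Lambda$ is an attractor, that is, it contains its local unstable manifolds. Then either $\Lambda$ is a finite union of closed immersed analytic curves, or $\delta^s\equiv\min\{1,t_1\}$ and $\dim_H\Lambda=\min\{2,1+t_1\}$.
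\end{cor}

We do not compute $\delta^s$ when exact overlaps are present. Section 5 shows that this case occurs, and gives a family in which it can be excluded by hand.

Let us compare these results with earlier work. Simon \cite{Si} obtained the pressure formula for a special class of non-invertible maps. Simon and Solomyak \cite{SS} obtained it for almost every parameter in families of horseshoes. Results for individual overlapping systems go back to Hochman \cite{Ho}, who treated exponentially separated self-similar sets. His method was carried to planar self-affine sets in \cite{BHR}, and to exponentially separated analytic systems on the line by Rapaport \cite{Ra}. The result closest to ours is the dichotomy of Ren \cite{Re} for the attractors of $(x,y)\mapsto(bx \bmod 1,\gamma y+\phi(x))$ with $\phi$ analytic. Corollary \ref{att} needs neither linearity nor a skew product structure. Non-integrability also governs the dimension formula for surface repellers in \cite{LPTX}.

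The exact overlaps conjecture for similarities of the line was recently proved by OpenAI \cite{OA} and by Kittle and Kogler \cite[Theorem 1.1]{KK}. We use the following form of it.
\begin{quote}
(EO) \emph{Consider $N$ contracting similarities of $\R$ such that distinct words of equal length give distinct maps. Then the self-similar measure with equal weights has dimension $\min\{1,\log N/\chi\}$, where $\chi>0$ is its Lyapunov exponent.}
\end{quote}
It enters once, in the proof of Theorem \ref{ov}. Theorem \ref{int} does not depend on it.

Several of our tools have known sources. Proposition \ref{ent} is an entropy growth statement of Hochman's type. Its proof adds up small independent displacements from far apart blocks of letters, as in \cite{KK,OA}. Lemma \ref{pull} is in the spirit of the bootstrap for Anosov splittings \cite{HK,Ha}. Lemma \ref{cross} is a version, for Cantor families of curves, of theorems on separate regularity \cite{Sc,Jo,Ll}. The flows in Lemma \ref{gap} are constructed by the method of \cite{Na,Be,LR}.

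\section{Proof of Theorem \ref{int}.}

Logarithms are to base $2$. We write $\D_R=\{z\in\mathbb C:|z|<R\}$ and $[y]_t=\lfloor2^ty\rfloor$. The symbols $H$ and $I$ denote Shannon entropy and mutual information. Constants $C,c>0$ may change from line to line.

We first pass to a horseshoe with overlaps. A dimension drop will force two long branches to agree, to very high precision, on many unstable leaves. From this we deduce that the unstable direction is analytic along stable leaves, and then that it is analytic in both variables.

\subsection*{Horseshoes with overlaps}
A \emph{crossed map} is a map $F$ given by
\[
F(A(x,y),y)=(x,B(x,y)),\qquad (x,y)\in\D_4^2 .
\]
Here $A,B:\D_4^2\to\D_1$ are holomorphic and real at real points, their partial derivatives are at most $1/100$, and $A(\cdot,y)$, $B(x,\cdot)$ are univalent. A \emph{horseshoe} is a finite family $(F_a)_{a\in\cA}$ of at least two crossed maps with disjoint domains. Their ranges may overlap. For $w=w_1\dots w_n$ put $F_w=F_{w_1}\circ\dots\circ F_{w_n}$.

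Let $\cV$ be the compact space of \emph{vertical curves} $x=S(y)$, where $S:\D_4\to\overline\D_1$ is holomorphic, real on the real axis, and $|S'|\le1/10$. \emph{Horizontal curves} $y=U(x)$ are defined likewise. A vertical and a horizontal curve meet in exactly one point. Images under $F_w$ of horizontal curves are horizontal, and $S^w:=F_w^{-1}(S)$ is vertical. In the coordinate $y$, the map $F_w:S^w\to S$ is a univalent map $g_{S,w}:\D_4\to\D_1$. We have $g_{S,vw}=g_{S,v}\circ g_{S^v,w}$ and $|g'_{S,a}|\le1/50$. Also
\begin{equation}\label{sep}
\begin{gathered}
\sup|S^w-\tilde S^w|\le2^{-|w|}\sup|S-\tilde S|,\qquad
\inf_{\D_3}|S^w-\tilde S^w|\ge C^{-|w|}\inf_{\D_3}|S-\tilde S|,\\
\inf_{\D_3}|S^a-\tilde S^b|\ge c\quad\text{for letters }a\ne b .
\end{gathered}
\end{equation}
Put $s(w)=\lfloor-\log|g'_{S,w}(0)|\rfloor$, with $S$ the vertical axis. By Koebe's theorem and \eqref{sep}, for all $S\in\cV$ and $y,y'\in\D_3$,
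\begin{equation}\label{bd}
|g_{S,w}(y)-g_{S,w}(y')|\asymp2^{-s(w)}|y-y'|,\qquad s(vw)=s(v)+s(w)+O(1).
\end{equation}
Moreover $|w|\le s(w)\le C|w|$, and $s(w)$ increases when letters are appended. The \emph{cell} of $w$ on $S$ is the pair
\[
c_S(w)=\big(s(w),[g_{S,w}(0)]_{s(w)}\big).
\]

For $\eta\in\cA^{\mathbb N}$, the \emph{unstable leaf} $U_\eta$ is the limit of the curves $F_{\eta_1\dots\eta_n}(U)$. Let $X_S(\eta)$ be the $y$-coordinate of $S\cap U_\eta$, so that $X_S(w\eta)=g_{S,w}(X_{S^w}(\eta))$. Let $\Lambda_S$ be the range of $X_S$, and let $\mu_S$ be its law when the letters are independent and uniform.

We also use a two-sided sequence $\omega$ of independent uniform letters. Put $\omega_{i,j}=\omega_{i+1}\dots\omega_j$ and
\[
S_j=\lim_{i\to-\infty}S^{\omega_{i,j}},\qquad X_j=X_{S_j}(\omega_{j+1}\omega_{j+2}\dots),\qquad s_j=s(\omega_{0,j}).
\]
The curves $S_0(\omega)$ are the \emph{stable leaves}. Finally put $h=\log\#\cA$, let $\chi$ be the almost sure limit of $s_n/n$, and let
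\[
\alpha=\inf\{\dim_HE:\ \mu_S(E)>0\text{ for some }S\in\cV\}.
\]
Every $\mu_S$ has lower local dimension at least $\alpha$ almost everywhere.

\begin{lem}\label{red}
Let $p\in\Lambda$ be periodic, and let $\delta^s(x)<t<\min\{1,t_1\}$. There is an analytic chart whose axes $S_p,U_p$ are the local stable and unstable manifolds of $p$, and a semigroup $\cF$ of crossed maps in this chart, all restrictions of iterates of $f$, with the following properties.
\begin{itemize}
\item[(i)] Some $F_0\in\cF$ fixes $p$. For $\hat x$ close to $\hat p$, the local unstable manifold of $\hat x$ is a limit of curves $F(U_p)$ with $F\in\cF$.
\item[(ii)] For every horseshoe in $\cF$, the stable and unstable leaves meet in points of $\Lambda$, and $\dim_H\Lambda_S\le\delta^s(x)$ for some $S\in\cV$.
\item[(iii)] There are $F_1,F_2\in\cF$, restrictions of the same iterate to disjoint domains, such that for all $G_1,G_2\in\cF$ the maps $F_0$, $G_1F_1$, $G_2F_2$ belong to a horseshoe in $\cF$ with $h>t\chi$.
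\end{itemize}
\end{lem}

\begin{proof}
This is the usual construction of horseshoes; see \cite{HO} for crossed maps. Since $t<t_1$, there are $\vp_0,c>0$ and, for arbitrarily large $n$, $(n,\vp_0)$-separated sets $E_n\subset\Lambda$ with $\sum_{E_n}|Df_s^n|^t\ge2^{cn}$.

At each point of $\hat\Lambda$ take an analytic chart of size $\vp\ll\vp_0$, with axes along $E^u$ and $E^s$, normalised by an adapted metric. At $\hat p$, straighten the invariant manifolds. Let $\delta\ll\vp$. If $\hat f\hat y$ is $\delta$-close to $\hat y'$, then $f$, read from the chart of $\hat y$ to that of $\hat y'$, is $C^1$-close on $\D_4^2$ to a hyperbolic diagonal linear map. Hence the composition along any long enough $\delta$-pseudo-orbit is a crossed map. Let $\cF$ consist of these compositions for pseudo-orbits from $\hat p$ to $\hat p$. By transitivity, any two points of $\hat\Lambda$ are joined by a $\delta$-pseudo-orbit of bounded length.

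For (i), go from $\hat p$ to $\hat f^{-j}\hat x$, follow the orbit to $\hat x$, jump to $\hat p$, and let $j\to\infty$. The first claim in (ii) follows from local maximality. For the second, let $S$ be the pull-back of the local stable manifold of $x$ along a pseudo-orbit which starts at $\hat p$ and ends with a long piece of a prehistory of $x$. An iterate of $f$ then embeds $\Lambda_S$ smoothly in $W^s_r(x)\cap\Lambda$.

For (iii), join both ends of each orbit segment from $E_n$ to $\hat p$. Keep a subfamily in which the joining pieces have the same lengths and the derivatives $|Df^n_s|$ agree up to a factor $2$. This can be done at the cost of a factor $O(n)$ in the sum. The resulting maps have disjoint domains. Let $F_0$ follow the orbit of $p$ for a longer time than these maps. Its domain meets at most one of theirs, and we discard that one. Set two more aside as $F_1,F_2$. For large $n$, the remaining family $\cA_0$ satisfies $h>t\chi$. So does $\cA_0^k\cup\{F_0,G_1F_1,G_2F_2\}$, if $k$ is large enough.
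\end{proof}

\subsection*{Two entropy estimates}
We now fix an arbitrary horseshoe.

\begin{lem}\label{cell}
We have $H(c_{S_0}(\omega_{0,m})\mid S_0)\le\alpha\chi m+O(\log m)$.
\end{lem}

\begin{proof}
Put $J_S(w)=g_{S,w}([-2,2])$. For $w\in\cA^m$, let $N_S(w)$ count the words $w'\in\cA^m$ with $s(w')=s(w)$ and $J_S(w')\cap J_S(w)\ne\emptyset$. It is upper semi-continuous in $S$. Put $\nu=\EE\log N_{S_0}(\omega_{0,m})$. The words counted lie in boundedly many neighbouring cells. So Jensen's inequality gives
\[
\nu\le H(\omega_{0,m}\mid c_{S_0}(\omega_{0,m}),S_0)+O(1)=hm-H(c_{S_0}(\omega_{0,m})\mid S_0)+O(1).
\]

For each $y$, the sum of $1/N_S(w)$ over the words with $y\in J_S(w)$ is at most $Cm$. For $w=w^1\dots w^k$ with $w^i\in\cA^m$, put $\Pi(w)=\prod_iN_{S^{w^1\dots w^{i-1}}}(w^i)$. By induction, the sum of $1/\Pi(w)$ over the words with $y\in J_S(w)$ is at most $(Cm)^k$.

Fix $S$ and $\vp>0$. Call $w$ good if $\Pi(w)\le2^{k(\nu+\vp)}$ and $s(w)\le k(\chi m+\vp)$. The curves $S^{\omega_{0,j}}$ and $S_j$ are asymptotic. By the ergodic theorem and semi-continuity, almost surely $\omega_{0,km}$ is good for all large $k$. If a good $J_S(w)$ meets an interval of length $c2^{-k(\chi m+\vp)}$, it contains one of its endpoints. This happens for at most $2(Cm)^k2^{k(\nu+\vp)}$ good words, each of probability $2^{-hkm}$. The mass distribution principle now gives $\alpha\chi m\ge hm-\nu-\log(Cm)$.
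\end{proof}

The next statement says that, once the cell of a branch is known, it costs little to locate the image of a random leaf much more precisely.

\begin{pro}\label{ent}
If $\alpha<1$, then
\[
E(m):=\sup_nH\big([X_0]_{s_n+m}\ \big|\ c_{S_0}(\omega_{0,n}),\ (\omega_j)_{j\notin[1,n]}\big)=o(m).
\]
\end{pro}

\begin{proof}
For $j\le0$ put $\lambda_j(\omega)=g'_{S_j,\omega_{j,0}}(X_0)$. For sequences $\omega,\omega'$ which agree outside a finite window, put
\[
D(\omega,\omega')=\lim_{j\to-\infty}\frac{X_j(\omega')-X_j(\omega)}{\lambda_j(\omega)},\qquad
J(\omega,\omega')=\lim_{j\to-\infty}\frac{\lambda_j(\omega')}{\lambda_j(\omega)} .
\]
To the left of the window the two sequences have the same curves $S_j$. By bounded distortion, for such $j$ each quotient differs from its limit by a factor $\exp O(|X_j(\omega')-X_j(\omega)|)$. So for a fixed window the limits are uniform, and $D$ and $J$ are uniformly continuous. The function $J$ is a multiplicative cocycle, and
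\begin{equation}\label{coc}
D(\omega,\omega'')=D(\omega,\omega')+J(\omega,\omega')D(\omega',\omega'').
\end{equation}
Suppose that $E(m)>r_0m$ for some $r_0>0$ and arbitrarily large $m$.

\smallskip
\emph{Step 1: one exchange.} We claim that there are $B,r_1>0$ with the following property. For every $L$ there are a window $W=(-N,-k]$ with $k\ge L$ and a random sequence $\tilde\omega$, equal to $\omega$ outside $W$, such that:
\begin{itemize}
\item[(a)] $\tilde\omega|_W$ is uniform and independent of $(\omega_j)_{j>-k}$, and the pair $(\tilde\omega|_W,(\omega_j)_{j>-N})$ is independent of $(\omega_j)_{j\le-N}$;
\item[(b)] $|D(\omega,\tilde\omega)|\le B$ and $|J(\omega,\tilde\omega)-1|\le B/L$ almost surely;
\item[(c)] $|D(\omega,\tilde\omega)|\ge1/B$ with probability at least $r_1$.
\end{itemize}

Take $m\gg L$ and $n$ for which the entropy defining $E(m)$ exceeds $r_0m$. Let $\mathcal B$ be generated by $(\omega_j)_{j\notin[1,n]}$, and put $\tau_k=s(\omega_{n,n+k})\ge k$. Let $T$ record $s_n$, the sign of $\lambda:=g'_{S_0,\omega_{0,n+L}}(X_{n+L})$, and $\lfloor L\log|\lambda|\rfloor$. Given the cell and $\mathcal B$, the pair $(T,[X_0]_{s_n})$ takes $O(L)$ values. Fix an integer $b\ge12/r_0$. By the chain rule, the numbers
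\[
e_k=H\big([X_0]_{s_n+\tau_{k+b}}\ \big|\ [X_0]_{s_n+\tau_k},T,\mathcal B\big),\qquad k=0,b,2b,\dots,\quad k<m,
\]
have sum at least $r_0m-O(\log L)$. Each is at most $Cb$. Hence $e_k\ge r_0b/2$ for some $k\ge L$.

Resample $\omega_{0,n}$, conditionally independently given $[X_0]_{s_n+\tau_k}$, $T$ and $\mathcal B$, and call the result $\tilde\omega$. The new word is uniform and independent of $\mathcal B$. Always $|X_0(\tilde\omega)-X_0(\omega)|\le2^{-s_n-\tau_k}$. Let $\pi$ be the probability that this distance is at least $2^{-s_n-\tau_{k+b}}$. Fano's inequality gives $e_k\le3+Cb\pi$, so $\pi\ge r_0/4C=:r_1$.

The derivative $g'_{S_0,\omega_{0,n+k}}(X_{n+k})$ is comparable to $2^{-s_n-\tau_k}$. On passing to $\tilde\omega$ it changes by a factor $1+O(1/L)$. Indeed, $T$ is preserved, and for $j\ge n+L$ both $S_j$ and $X_j$ move by $O(2^{n-j})$. After shifting the index $n+k$ to $0$, we have (b) and (c).

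Finally, replace the letters of index at most $-N$, in both sequences, by the same fresh independent letters. This gives (a). If $N$ is large, (b) and (c) persist with $2B$ in place of $B$, by uniform continuity.

\smallskip
\emph{Step 2: many exchanges.} Let $m$ now be any large integer, and let $Q\ge2^{Cm}$. Choose $Q$ exchanges with parameters $m\ll L_1\ll\dots\ll L_Q$, where $L_q$ is large in terms of $Q$ and of the preceding windows. Make them conditionally independent given $\omega$. For $\sigma\subset\{1,\dots,Q\}$, let $\omega^\sigma$ result from performing the exchanges in $\sigma$. Reading the letters from right to left and using (a), we see that $\omega^\sigma$ has the law of $\omega$.

Put $D_q=D(\omega,\omega^{\{q\}})$. Then
\begin{equation}\label{cube}
\Big|D(\omega,\omega^\sigma)-\sum_{q\in\sigma}D_q\Big|\le1,\qquad \tfrac12\le J(\omega,\omega^\sigma)\le2 .
\end{equation}
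To see this, let $q=\max\sigma$ and $\sigma'=\sigma\setminus\{q\}$. By uniform continuity, the values of $D$ and $J$ at $(\omega^{\{q\}},\omega^\sigma)$ are as close as we wish to their values at $(\omega,\omega^{\sigma'})$. So \eqref{cube} follows by induction from \eqref{coc} and (b).

Let $\Omega$ be the event that $|D_q|\ge1/B$ for at least $r_1Q/2$ indices $q$. By (c), $\PP(\Omega)\ge r_1/2$.

\smallskip
\emph{Step 3: the contradiction.} Put
\[
e(R)=H\big([X_0]_{s_R}\ \big|\ [X_0]_{s_{R-m}},s_{R-m},s_R,S_0\big).
\]
Let $\phi(j)$ be minus the logarithm of the $\mu_{S_0}$-measure of the dyadic interval of level $j$ containing $X_0$. Gibbs' inequality gives $e(R)\le\EE(\phi(s_R)-\phi(s_{R-m}))$. By Lemma \ref{cell},
\[
\EE\phi(s_R)\le H(s_R,[X_0]_{s_R}\mid S_0)\le\alpha\chi R+O(\log R).
\]
Summing over multiples of $m$, we find that $e(R)\le\alpha\chi m+1$ for arbitrarily large $R$.

Take such an $R$, large in terms of the $Q$ windows, and shift the construction of Step 2 so that the index $0$ becomes $R$. Choose $\sigma$ uniformly and independently, and compute $e(R)$ with $\omega^*=\omega^\sigma$. We bound it below by revealing more. We reveal whether $\Omega$ occurs. On $\Omega$ we reveal everything except $\sigma$. Off $\Omega$ we reveal $(\omega^*_j)_{j\le R-m}$.

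On $\Omega$, \eqref{cube} shows that $s_R$ and $s_{R-m}$ vary with $\sigma$ only by $O(1)$, and that
\[
X_0(\omega^*)=X_0(\omega)+\lambda\Big(\sum_{q\in\sigma}D_q+O(1)\Big),\qquad|\lambda|\asymp2^{-s_R},
\]
with $\lambda$ independent of $\sigma$. By the Littlewood--Offord--Erd\H os inequality \cite{Er}, the sum falls in any unit interval with probability $O(Q^{-1/2})$. So the entropy at level $s_R$ is at least $\frac12\log Q-O(1)$. The sum has variance $O(Q)$. So the entropy at level $s_{R-m}$ is at most $\log(1+\sqrt Q\,2^{s_{R-m}-s_R})+O(1)$. The difference is at least $s_R-s_{R-m}-O(1)$. Hence $\Omega$ contributes at least $\PP(\Omega)\chi m-o(m)$.

Given $(\omega^*_j)_{j\le R-m}$ alone, the observed value of $(s_R,[X_0]_{s_R})$ has probability at most the $\mu_{S_{R-m}}$-measure of a ball of radius $C2^{s_{R-m}-s_R}$ about $X_{R-m}$. With probability $1-o(1)$ this is at most $2^{-\alpha\chi m+o(m)}$, uniformly in $R$ by stationarity. Conditioning on $\Omega^c$ costs at most one bit on average. The other conditioning variables take $O(m)$ values. So $\Omega^c$ contributes at least $\PP(\Omega^c)\alpha\chi m-o(m)$.

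Altogether $e(R)\ge(\alpha+(1-\alpha)r_1/2)\chi m-o(m)$. For large $m$ this is a contradiction.
\end{proof}

\subsection*{Analyticity along stable leaves}
The \emph{slope} of a direction transverse to $S\in\cV$ is the value of $dy/d(x-S(y))$ on it. Since $DF_a$ sends the tangent of $S^a$ to that of $S$, a slope field $\theta$ along $S$ pulls back to the slope field
\begin{equation}\label{slope}
a_{S,a}\cdot(\theta\circ g_{S,a})+b_{S,a}
\end{equation}
along $S^a$. The functions $a_{S,a}^{\pm1}$ and $b_{S,a}$ are holomorphic and uniformly bounded on $\D_3$.

\begin{lem}\label{pull}
For every $C_1$ there is $d$ with the following property. Let $u$ be a word of large length $k$. Let $\theta$ be a slope field along $S$, holomorphic and bounded by $C_1^k$ on the disc of radius $1/C_1$ about $g_{S,u}(0)$. Suppose that its pull-back by $F_u$ is bounded by $1$ at $d+1$ points of $\D_1$ with mutual distances at least $\tau$. Then the pull-back is bounded on $\D_2$ by a constant depending only on $C_1$ and $\tau$.
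\end{lem}

\begin{proof}
Write the successive pull-backs as $\theta_i=a_i\cdot(\theta_{i-1}\circ g_i)+b_i$, and put $b_0=\theta_0=\theta$. Define $A_0=1$ and $A_i=a_i\cdot(A_{i-1}\circ g_i)$. The functions $A_i$ have uniformly bounded distortion on $\D_2$, and
\[
\frac{A_k(0)}{A_k}\,\theta_k=\sum_{i=0}^k\frac{A_k(0)\,b_i}{A_i}\circ g_{i+1}\circ\dots\circ g_k .
\]
Let $z_i=g_{i+1}\circ\dots\circ g_k(0)$. Let $\psi_i$ be $g_1\circ\dots\circ g_i$ followed by the affine map which makes $\psi_i(z_i)=0$ and $\psi_i'(z_i)=1$. Then $g_{i+1}\circ\dots\circ g_k=\psi_i^{-1}(\lambda_i\psi_k)$, where $|\lambda_i|\le2^{i-k}$. So the $i$-th term is $\beta_i(\lambda_i\psi_k)$, where $\beta_i$ is holomorphic and $O((CC_1)^{k-i})$ on a disc of fixed radius about $0$.

The terms with $k-i$ bounded are bounded. In the others, replace $\beta_i$ by its Taylor polynomial of degree $d$. The errors are $O((CC_12^{-d})^{k-i})$, which is summable for large $d$. Thus the left side equals $P\circ\psi_k+O(1)$ on $\D_2$, with $\deg P\le d$. The $d+1$ given values bound the polynomial $P$.
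\end{proof}

Call a horseshoe \emph{non-degenerate} if it has at least two unstable leaves. It then has infinitely many, because each $F_a$ acts on them as an injective contraction. In this case every $\Lambda_S$ is infinite. Indeed, $N$ distinct leaves have only finitely many mutual intersections in $\D_2^2$. So they cut one of the disjoint curves $S^w$, $w\in\cA^n$, in $N$ distinct points, once $n$ is large. By compactness of $\cV$, for each $d$ every $\Lambda_S$ contains $d+1$ uniformly separated points.

\begin{pro}\label{along}
Suppose that the horseshoe is non-degenerate and that $\alpha<\min\{1,h/\chi\}$. Then for every stable leaf $S$ there is a holomorphic function $\theta_S$ on $\D_2$ such that each $U_\eta$ crosses $S$ with slope $\theta_S(X_S(\eta))$. The functions $\theta_S$ are uniformly bounded.
\end{pro}

\begin{proof}
Fix a large $K$. Take $S=S_0$, a uniform word $w\in\cA^n$ and uniform sequences $\eta^1,\dots,\eta^q$, all independent. Let $m=C_2n$, where $C_2$ is a large constant. Consider the data
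\[
c_S(w),\qquad\text{the last $K$ letters of }w,\qquad[X_S(w\eta^j)]_{s(w)+m}\quad(j\le q).
\]
By Lemma \ref{cell} and Proposition \ref{ent}, their entropy given $S$ and the $\eta^j$ is at most $\alpha\chi n+o(n)$. So for large $n$, the data fail to be an injective function of $w$ with probability at least $(h-\alpha\chi)/2h$. We choose $q$ so large that, with probability close to $1$, the $\eta^j$ visit every cylinder of length $K$. Then there are $S$, such sequences $\eta^j$, and words $w\ne\tilde w$ with the same data.

Let $k\ge K$ be the length of the longest common suffix of $w$ and $\tilde w$. Write $w=vu$ and $\tilde w=\tilde vu$ with $|u|=\lfloor\vp k\rfloor$, where $\vp\le1/2$ is a small constant. By \eqref{sep}, the function $\delta=S^{\tilde v}-S^v$ satisfies
\[
C^{-k}\le|\delta|\le C2^{-k/2}\quad\text{on }\D_3 .
\]
The leaf $U_{u\eta^j}$ meets $S^v$ and $S^{\tilde v}$ at heights $y_j$ and $\tilde y_j$. We have $s(v)=s(\tilde v)+O(1)$ and $|g_{S,v}(y_j)-g_{S,\tilde v}(\tilde y_j)|\le2^{-s(w)-m}$. So $\gamma=g_{S,\tilde v}^{-1}\circ g_{S,v}$ is defined and bounded on a disc of fixed radius about $g_{S^v,u}(0)$, and $\gamma(y_j)=\tilde y_j+O(2^{-m})$.

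Let $\vartheta_j$ be the slope of this leaf at $S^v$. Taylor's formula gives $\tilde y_j-y_j=\vartheta_j\delta(\tilde y_j)+O(|\delta(\tilde y_j)|^2)$. Cauchy's estimate then gives $\delta(y_j)=\delta(\tilde y_j)(1+O(2^{-k/2}))$. If $C_2$ is large, the holomorphic function
\[
\theta=(\gamma-\id)/\delta
\]
therefore satisfies $\theta(y_j)=\vartheta_j+O(2^{-k/2})$. Also $|\theta|\le C_1^{|u|}$, where $C_1$ depends on $\vp$ but not on $K$.

Pull $\theta$ back by $F_u$. By \eqref{slope}, errors grow by at most $C^{\vp k}$, and we fix $\vp$ so that this is at most $2^{k/4}$. We obtain a slope field along $S^w$ which gives the slopes of all $U_{\eta^j}$ up to $O(2^{-K/4})$. For large $K$, the points $X_{S^w}(\eta^j)$ include $d+1$ uniformly separated ones. By Lemma \ref{pull}, this field is bounded on $\D_2$ independently of $K$. Let $K\to\infty$ along a subsequence. We get a curve $S_\infty\in\cV$ and a bounded holomorphic slope field along it which is tangent to every unstable leaf.

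The pull-back of this field to any $S_\infty^u$ is again tangent to every unstable leaf. For long $u$ it is uniformly bounded, by Lemma \ref{pull}. Every stable leaf is a limit of such curves, so Montel's theorem completes the proof.
\end{proof}

\subsection*{Joint analyticity}

\begin{lem}\label{cross}
For every $C_0$, the following holds when $R$ is large. Let $S_i,U_i$, $i\ge1$, be holomorphic maps from a neighbourhood of $\overline\D_R$ to $\D_1$. Suppose that for $N=2,4,8,\dots$ and all $i\le N$,
\[
\prod_{j\le N,\,j\ne i}|S_i-S_j|\ge C_0^{-N},\qquad\prod_{j\le N,\,j\ne i}|U_i-U_j|\ge C_0^{-N}\qquad\text{on }\overline\D_R .
\]
Let $\theta$ be a bounded function on the union of the curves $x=S_i(y)$ and $y=U_j(x)$, holomorphic on each of them. Then some holomorphic function on $\D_2^2$ agrees with $\theta$ on the curves $S_i$.
\end{lem}

\begin{proof}
Assume $|\theta|\le1$. In this proof $C$ depends only on $C_0$, and $N$ is a power of $2$, large in terms of $R$. Put
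\[
a(x,y)=\prod_{i\le N}(x-S_i(y)),\qquad b(x,y)=\prod_{j\le N}(y-U_j(x)).
\]
The set $Z=\{a=b=0\}$ consists of $N^2$ points of $\D_1^2$, at which the Jacobian $\mathrm{Jac}=a_xb_y-a_yb_x$ is non-zero. For holomorphic $\phi$ put $\ell(\phi)=\sum_Z\theta\phi/\mathrm{Jac}$. The residue theorem on each $S_i$ gives
\[
\ell(\phi)=\sum_{i\le N}\frac1{2\pi\sqrt{-1}}\oint_{|y|=R}\frac{\theta\,\phi}{a_x\,b}\big(S_i(y),y\big)\,dy .
\]
Hence $|\ell(x^ky^l)|\le C^NR^{l-N}$. Using the curves $U_j$ instead, we get the bound $C^NR^{k-N}$. So $|\ell(x^ky^l)|\le C^NR^{(k+l)/2-N}$. With $R_1=2\sqrt R$, Cauchy's estimates yield
\begin{equation}\label{mom}
|\ell(\phi)|\le(C/R)^N\sup_{\D_{R_1}^2}|\phi| .
\end{equation}

Taking difference quotients in one variable at a time, write
\[
a(z)-a(\zeta)=\sum_{k=1}^2a_k(z,\zeta)(z_k-\zeta_k),
\]
and likewise for $b$. Put $K=a_1b_2-a_2b_1$. Then $K(\zeta,\zeta)=\mathrm{Jac}(\zeta)$, and $K(z,\zeta)=0$ for distinct $z,\zeta\in Z$. So $P_N(z)=\ell(K(z,\cdot))$ equals $\theta$ on $Z$. For $z,\zeta\in\D^2_{R_1}$ we have $|K|\le(CR_1)^{2N}$. By \eqref{mom}, $|P_N|\le C^N$ on $\D_{R_1}^2$.

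On $S_i$, $i\le N$, the function $P_N-\theta$ has $N$ zeros with $|y|<1$. It is therefore at most $(C/R_1)^N$ for $|y|<2$. Now fix $y\in\D_2$. The function $x\mapsto(P_{2N}-P_N)(x,y)$ is at most $C^N$ on $\D_{R_1}$, and at most $(C/R_1)^N$ at the $N$ nodes $S_i(y)$. Lagrange interpolation with remainder bounds it by $(C/R_1)^N$ on $\D_2$. For large $R$, the $P_N$ thus converge on $\D_2^2$ to the required function.
\end{proof}

\subsection*{End of the proof}
Apply Lemma \ref{red}. If $F(U_p)=U_p$ for all $F\in\cF$, then (i) shows that $Y=y$ will do.

Otherwise, for some $F\in\cF$ and large $l$, the map $F_*=FF_0^lF_1$ moves $U_p$. Then $\{F_0,F_*\}$ is a non-degenerate horseshoe. For any $G\in\cF$ and $l\ge1$, (iii) gives a horseshoe containing $F_0$, $F_*$ and $GF_0^lF_2$. By (ii), it satisfies $\alpha<t<\min\{1,h/\chi\}$, so Proposition \ref{along} applies. For a stable leaf $S$ of $\{F_0,F_*\}$, the function $\theta_S$ does not depend on $G$ and $l$, since the leaves of $\{F_0,F_*\}$ prescribe it on an infinite compact set. Let $l\to\infty$ and use (i). It follows that
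\begin{equation}\label{all}
W^u_r(\hat x)\text{ is tangent to }\theta_S,\text{ for all such $S$ near $p$ and all $\hat x$ near }\hat p .
\end{equation}

Choose a leaf $U_\eta$ of $\{F_0,F_*\}$ which misses $p$. For large $l$, the leaf $F_0^l(U_\eta)$ is disjoint from $U_p$. Let $e_1$ be a long prefix of $0^l\eta$, and let $e_0=0^{|e_1|}$. The images of horizontal curves under $F_{e_0}$ and under $F_{e_1}$ are then uniformly apart over $\D_3$. So for these two blocks, \eqref{sep} also holds for horizontal curves.

For $N=2^k$, consider the $N$ curves $S_p^w$ and the $N$ curves $F_w(U_p)$, where $w\in\{e_0,e_1\}^k$. Both families increase with $k$. Seen from a given curve, the others in its family fall into groups indexed by $1\le i\le k$, where the $i$-th group has $2^{k-i}$ curves at distance at least $C^{-i}$. Since $\sum_i i2^{k-i}\le2N$, the product bounds of Lemma \ref{cross} hold on $\D_3$.

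Let $\lambda_u,\lambda_s$ be the multipliers of $F_0$ at $p$. Pull the first family back by $F_0^l$ and push the second forward by $F_0^l$. Then divide $x$ by $C|\lambda_u|^{-l}$ and $y$ by $C|\lambda_s|^l$. By bounded distortion, the new curves satisfy the hypotheses of Lemma \ref{cross}, with $C_0$ independent of $l$ and with $R\to\infty$ as $l\to\infty$. As $\theta$ we take the value of $dy/dx$, in the original coordinates, on the unstable direction. This is $U'$ on a horizontal curve $U$, and $\theta_S/(1+S'\theta_S)$ on a vertical curve $S$. It is bounded, because $S'$ is small for large $l$.

We obtain a holomorphic function $\Theta$ on a bidisc about $p$. It is determined by its values on the infinitely many curves $S_i$, so it is real at real points. For $\hat x$ near $\hat p$, let $y=U(x)$ be the local unstable manifold of $\hat x$. By \eqref{all}, $U'(x)=\Theta(x,U(x))$ at all its crossings with the $S_i$, and hence identically near $p$. The first integral $Y$ of this differential equation with $Y(0,y)=y$ is the required function. \hfill$\Box$

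\section{Proof of Theorem \ref{ov}.}

We need the following statement about maps of one variable. Let $(g_a)_{a\in\cA}$ be real univalent maps $\D_4\to\D_1$ with $|g_a'|\le1/100$. We regard them as a horseshoe, with $B_a(x,y)=g_a(y)$ and with affine maps $A_a(x)$ having disjoint ranges. Then $g_w$, $c(w)$ and $\mu$ do not depend on $S$.

\begin{pro}\label{ifs}
If the maps $g_a$ have no common fixed point and $\alpha<\min\{1,h/\chi\}$, then $g_v=g_w$ for two distinct words of equal length.
\end{pro}

\subsection*{Deduction of the theorem}
We keep the notation from the end of Section 2. Suppose first that $\cF$ fixes $U_p$. Then $F_1F_0^k$ and $F_2F_0^k$ map disjoint arcs of $U_p$ onto $U_p$. By Lemma \ref{red}(i), the two preimages of $p$ form an exact overlap.

Otherwise, take a horseshoe $\cA$ containing $F_0$ and $F_*$, with $h>t\chi$. For $S$ close to $S_p$, the map $Y_S(y)=Y(S(y),y)$ is close to the identity on a fixed small disc. Fix a large $k$. For a word $v$ which begins and ends with $0^k$, put
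\[
G_v=g_{S_p,v}\circ Y_{S_p^v}^{-1}.
\]
This is a strong contraction of a small disc about $0$ into itself. If $\eta$ begins with $0^k$, then $Y$ is constant on $U_\eta$ near $p$, and so $X_{S_p}(v\eta)=G_v(X_{S_p}(\eta))$. Infinitely many such leaves accumulate on $U_p$. By analyticity, $G_{vv'}=G_vG_{v'}$, and
\begin{equation}\label{semi}
Y\circ F_v=G_v\circ Y\quad\text{near the point }z_v=S_p^v\cap U_p .
\end{equation}

Consider the maps $G_v$ with $v=0^kw0^k$, $w\in\cA^n$. For large $n$ they have no common fixed point, since $\Lambda_{S_p}$ is infinite. Their ratio of entropy to exponent tends to $h/\chi>t$. With $S$ as in Lemma \ref{red}(ii), their attractor is a diffeomorphic image of a part of $\Lambda_{S^{0^k}}$, and hence of a part of $\Lambda_S$. So its dimension is less than $t$.

After rescaling, Proposition \ref{ifs} gives distinct words $v,\tilde v$ of equal length with $G_v=G_{\tilde v}$. Replacing them by $v\tilde v$ and $\tilde vv$, we may assume that $F_v$ and $F_{\tilde v}$ are restrictions of the same iterate of $f$. The points $z_v\ne z_{\tilde v}$ lie in $\Lambda$ and have the same image in $S_p$. By \eqref{semi}, $\varphi=F_{\tilde v}^{-1}F_v$ satisfies $Y\circ\varphi=Y$. By Theorem \ref{int}, this is an exact overlap at $p$.

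\medskip
It remains to prove Proposition \ref{ifs}. Suppose that distinct words of equal length give distinct maps. Let $\psi$ be the Koenigs map of one of the maps, say $g_0$. It is real and univalent on $\D_4$, and $\psi g_0\psi^{-1}(z)=\lambda z$. By (EO), \emph{the maps $\psi g_a\psi^{-1}$ are not all affine}. By Lemma \ref{cell}, there is $c_0>0$ such that, for large $\ell$ and uniform $w\in\cA^\ell$,
\begin{equation}\label{excess}
H(w\mid c(w))\ge c_0\ell .
\end{equation}
So cells contain arbitrarily many distinct maps. By Montel's theorem, there are maps $\delta_n=g_{v_n}^{-1}g_{w_n}\ne\id$ which tend to the identity uniformly on $\D_2$.

\subsection*{Conjugation has no almost invariant measures}
For small $\rho$, let $\Gamma_\rho$ be the closure, under locally uniform convergence, of the set of maps $\gamma=g_v^{-1}g_w$ which are defined on $\D_2$ and satisfy $|\gamma-\id|\le\rho$ there. It is compact. On it, the map $T_a\gamma=g_a^{-1}\gamma g_a$ is continuous, and it is injective by analyticity. We write $\|\cdot\|$ for total variation.

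\begin{lem}\label{gap}
There are $\rho,\kappa>0$ such that $\max_a\|T_a\nu-\nu\|\ge\kappa\,\nu(\Gamma_\rho\setminus\{\id\})$ for every probability measure $\nu$ on $\Gamma_\rho$.
\end{lem}

\begin{proof}
Otherwise there are $\rho_n\to0$ and probability measures $\nu_n$ on $\Gamma_{\rho_n}\setminus\{\id\}$ with $\|T_a\nu_n-\nu_n\|\to0$ for all $a$.

\smallskip
\emph{A Lie algebra.} Let $\mathcal P$ consist of the finite compositions of the maps $g_a|_{\D_2}$ and their inverses. Let $\mathfrak g$ be the set of vector fields on $\D_2$ which are locally uniform limits of $(\phi_n-\id)/\vp_n$, with $\phi_n\in\mathcal P$ and $\vp_n\downarrow0$. By Euler's method, the time-$t$ map of such a field is a uniform limit of elements of $\mathcal P$, near any compact set whose trajectory stays in $\D_2$. Taking products, inverses and commutators of flows, we see that $\mathfrak g$ is a closed real Lie algebra. It is invariant under every pull-back $g_a^*$.

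Use the coordinate $z=\psi(y)$. We may assume $\delta_n(0)\ne0$. If not, conjugate $\delta_n$ by $g_0^kg_a$, where $g_a(0)\ne0$ and $k$ is large. With $e_n=\sup|\delta_n-\id|$, we have
\[
g_0^{-k}\delta_ng_0^k(z)=z+\lambda^{-k}\delta_n(0)+O(e_n).
\]
Choosing $k$ with $|\lambda^{-k}\delta_n(0)|\asymp\sqrt{e_n}$ shows that $\partial_z\in\mathfrak g$. Normalised iterates of $g_0^*$ extract the lowest Taylor term of a field. So $\mathfrak g$ contains every monomial field which occurs in one of its elements.

If $z^j\partial_z\in\mathfrak g$ for some $j\ge3$, then brackets give all real polynomial fields. Otherwise $\mathfrak g$ is $\langle\partial_z\rangle$, $\langle\partial_z,z\partial_z\rangle$ or $\mathfrak{sl}_2=\langle\partial_z,z\partial_z,z^2\partial_z\rangle$. In the first two cases every $g_a^*$ preserves $\R\partial_z$, so all $g_a$ are affine. This was excluded.

\smallskip
\emph{The case $\mathfrak g=\mathfrak{sl}_2$.} Here $1/g_a'$, $g_a/g_a'$ and $g_a^2/g_a'$ are polynomials of degree at most $2$. So all $g_a$, and all $\gamma\in\Gamma_\rho$, are M\"obius maps. Push $\nu_n$ to the projective space of $\mathfrak{sl}_2$ by $\gamma\mapsto\R\log\gamma$, and take a limit. The limit is invariant under all $g_a^*$. Invariance under $g_0^*$ confines it to the three monomial fields. The zeros of its atoms then form a non-empty subset of $\{0,\infty\}$ which is invariant under all $g_a$. Since $g_a(0)\ne\infty$, either all $g_a$ fix $0$ or all are affine. Both were excluded.

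\smallskip
\emph{The case where $\mathfrak g$ contains all real polynomial fields.} Return to the coordinate $y$, and write $V=\gamma-\id$. If $\tilde\gamma=T_a\gamma$, then $V\circ g_a=(1+O(\rho_n))\,g_a'\tilde V$. Fix $\phi\in\mathcal P$. Chaining couplings, we get random maps $\gamma,\tilde\gamma$, both of law $\nu_n$, such that with probability $1-o(1)$
\begin{equation}\label{cpl}
V\circ\phi=(1+o(1))\,\phi'\,\tilde V\quad\text{on the domain of }\phi .
\end{equation}
Pass to a subsequence along which the ratios $\sup_A|V|/\sup_B|V|$ converge jointly in law, for all closed discs $A,B\subset\D_2$ with rational centres and radii. Call the limits $R(A,B)\in[0,\infty]$.

Let $O_1,O_2$ be open discs with disjoint closures in the upper half of $\D_2$. Let $A,A'\subset O_1$ and $B,B'\subset O_2$. An affine flow carries $A$, within $O_1$, onto a disc slightly smaller than $A'$. Another carries $B$, within $O_2$, onto a disc slightly larger than $B'$. Apply Runge's theorem on $\psi(\overline O_1)$, $\psi(\overline O_2)$ and their mirror images. It shows that one field in $\mathfrak g$ approximates both generators. Hence one $\phi\in\mathcal P$ approximates both affine maps. Writing $r_A$ for the radius of $A$, we get from \eqref{cpl} that
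\begin{equation}\label{dom}
R(A',B')\ \text{ stochastically dominates }\ \frac{r_{A'}\,r_B}{4\,r_A\,r_{B'}}\,R(A,B).
\end{equation}

So the events $\{R(A,B)=\infty\}$, for $A\subset O_1$ and $B\subset O_2$, all have the same probability. They are monotone in $A$ and in $B$, and therefore coincide almost surely. Take tiny discs $A,B,A'$ at the vertices of an equilateral triangle, and move one disc at a time:
\[
(A,B)\to(A',B)\to(A',A)\to(B,A).
\]
We find that the disjoint events $\{R(A,B)=\infty\}$ and $\{R(B,A)=\infty\}$ coincide. So both are null.

Consequently $V/\sup_B|V|$ is tight among holomorphic functions on a disc $O_1\supset A$, and a limit $W$ is almost surely not identically zero. But \eqref{dom}, with $A$ shrinking to a point $y$ and the other discs fixed, gives $W(y)=0$ almost surely. This holds for every rational $y\in O_1$, a contradiction.
\end{proof}

We use the lemma as follows. Let $u\in\cA^\ell$ be uniform, and let $\gamma_0,\dots,\gamma_\ell\in\Gamma_\rho$ be random maps with $\gamma_j=T_{u_j}\gamma_{j-1}$. Then
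\begin{equation}\label{info}
I(u;\gamma_0)\le4\vp\ell\ \text{ and }\ I(u;\gamma_\ell)\le4\vp\ell\quad\Longrightarrow\quad\PP(\gamma_0\ne\id)\le C(\sqrt\vp+1/\ell).
\end{equation}
Indeed, the chain rule gives $\sum_jI(u_j;\gamma_{j-1})\le I(u;\gamma_0)$. Since the $T_a$ are injective, it also gives $\sum_jI(u_j;\gamma_j)\le I(u;\gamma_\ell)$. Let $\nu_j$ be the law of $\gamma_j$. Conditioning on $u_j=a$ and using Pinsker's inequality, we get
\[
\|T_a\nu_{j-1}-\nu_j\|\le C\sqrt{I(u_j;\gamma_{j-1})}+C\sqrt{I(u_j;\gamma_j)} .
\]
Now apply Lemma \ref{gap} to the average of $\nu_0,\dots,\nu_{\ell-1}$. Note that $\gamma_0=\id$ if and only if $\gamma_j=\id$.

\subsection*{Proof of Proposition \ref{ifs}}
We construct two long words which give almost the same map and differ in many places, but differ by little entropy. Choose in this order: $\vp$ small, $\ell$ large, $d$ large, and $K$ large.

By \eqref{excess}, the cells containing at least $2^{\vp\ell}$ words of length $\ell$ have total probability at least $c_1=c_0/2h$. Split these cells into \emph{classes} of between $2^{\vp\ell}$ and $2^{2\vp\ell}$ words. Let every other word be its own class. Given its class, a uniform word has entropy at least $c_1\vp\ell$.

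Fix a constant $\rho'\ll\rho$. By Montel's theorem, we can split every cell, for words of any length, into boundedly many \emph{fine cells} in which $|g_w-g_{\tilde w}|\le\rho'2^{-s(w)}$ on $\D_2$. For independent uniform words $w',w''$ with $|w''|=\ell$, we have
\begin{equation}\label{fine}
H\big(\text{fine cell of }w'w''\ \big|\ c(w'),c(w'')\big)\le E(C\ell)+O(1).
\end{equation}
To see this, take $\bar w$ uniformly in the cell of $w''$, and apply $g_{\bar w}$ to an independent point of law $\mu$. The result $y$ has law $\mu$ and is independent of $w'$. Conditioning on $y$ does not change the left side of \eqref{fine}. Also $g_{w'}(y)=g_{w'w''}(0)+O(2^{-s(w'w'')})$. So \eqref{fine} follows from the definition of $E$.

Let $w=v_1u_1\dots v_Ku_K$ consist of independent uniform blocks of length $\ell$. Let $y_1,\dots,y_d$ be independent points of law $\mu$. They are almost surely distinct, since $\mu$ has no atoms when there is no common fixed point. Put $m=C_3dK\ell$, with $C_3$ a large constant. Let $\mathcal G$ be generated by:
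\begin{itemize}
\item the points $y_j$, the blocks $u_i$ and the classes of the blocks $v_i$;
\item the fine cells of the $2K$ prefixes of $w$ made of whole blocks;
\item the numbers $[g_w(y_j)]_{s(w)+m}$.
\end{itemize}
By \eqref{fine} and Proposition \ref{ent},
\[
H(v_1,\dots,v_K\mid\mathcal G)\ge Kc_1\vp\ell-2K(E(C\ell)+O(1))-dE(m)\ge Kc_1\vp\ell/2 .
\]
Let $\tilde w=\tilde v_1u_1\dots\tilde v_Ku_K$ be a conditionally independent copy of $w$ given $\mathcal G$. Fano's inequality gives $H(v_i\mid\mathcal G)\le1+2\vp\ell\,\PP(v_i\ne\tilde v_i)$. Hence
\begin{equation}\label{diff}
\frac1K\sum_i\PP(v_i\ne\tilde v_i)\ge c_1/5 .
\end{equation}

Let $w',\tilde w'$ be the prefixes ending with $v_i,\tilde v_i$. For the prefix $u$ of $u_i$ of length $j$, put $\gamma_{i,j}=g_{\tilde w'u}^{-1}g_{w'u}$. The function $g_{w'}-g_{\tilde w'}$ has derivative $O(\rho'2^{-s(w')})$ on $\D_1$, and is $O(\rho'2^{-s(w'u_i)})$ at $g_{u_i}(0)$. So it is $O(\rho'2^{-s(w'u)})$ on $g_u(\D_2)$. Therefore $\gamma_{i,j}\in\Gamma_\rho$. These maps evolve by the $T_a$ along $u_i$, and
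\begin{equation}\label{link}
\gamma_{i-1,\ell}\circ g_{v_i}=g_{\tilde v_i}\circ\gamma_{i,0}.
\end{equation}

Let $\mathcal Z$ consist of all $v_i$, $\tilde v_i$ and $y_j$. Since $\tilde v_i$ lies in the class of $v_i$, we have $I(u_1,\dots,u_K;\mathcal Z)\le2\vp\ell K$. The map $\gamma_{i,0}$ is a function of $\mathcal Z$ and $u_1,\dots,u_{i-1}$. So
\begin{equation}\label{fwd}
\sum_iI(u_i;\gamma_{i,0})\le2\vp\ell K .
\end{equation}

For the other end, let $w'',\tilde w''$ be the suffixes following $u_i$. The map $\gamma=\gamma_{i,\ell}$ satisfies
\[
|\gamma(g_{w''}(y_j))-g_{\tilde w''}(y_j)|\le C2^{-m},\qquad j\le d .
\]
Let $\gamma_i^*$ be the first map with this property in a fixed enumeration of the maps $g_v^{-1}g_{v'}\in\Gamma_\rho$. It is a function of $\mathcal Z$ and $u_{i+1},\dots,u_K$. So \eqref{fwd} also holds with $\gamma_i^*$ in place of $\gamma_{i,0}$.

The nodes $g_{w''}(y_j)$ are at least $2^{-CK\ell}\min_{j\ne j'}|y_j-y_{j'}|$ apart. If $C_3$ and then $K=K(d)$ are large, it follows that with probability at least $1-1/d$ all divided differences of $\gamma_{i,\ell}-\gamma_i^*$ at these nodes are at most $1/d$. As $d\to\infty$, any limit of such functions has infinitely many zeros in $\overline\D_1$, counted with multiplicity, and so vanishes. Thus $\gamma_{i,\ell}-\gamma_i^*\to0$ locally uniformly in probability, uniformly in $i$.

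Finally, choose $i$ uniformly in $\{2,\dots,K\}$. Let $d\to\infty$, and take a limit in law of
\[
\big(u_{i-1},(\gamma_{i-1,j})_j,v_i,\tilde v_i,u_i,(\gamma_{i,j})_j\big).
\]
Mutual information is lower semi-continuous. So \eqref{info} applies to both limiting chains of maps. Outside an event of probability $C(\sqrt\vp+1/\ell)$, both chains equal the identity. Then \eqref{link} gives $g_{v_i}=g_{\tilde v_i}$, that is, $v_i=\tilde v_i$. Since $c_1$ does not depend on $\vp$ and $\ell$, this contradicts \eqref{diff}. This proves Proposition \ref{ifs} and Theorem \ref{ov}. \hfill$\Box$

\section{Proofs of Proposition \ref{conv} and of the corollaries.}

\noindent\emph{Proof of Proposition \ref{conv}.}
Take a fine Markov partition of the Smale space $(\hat\Lambda,\hat f)$ (see \cite{Ru}), and a periodic point $\hat p$ whose orbit avoids its boundary. Let $z,z'$ form an exact overlap at $p$, with prehistories $\hat z,\hat z'$ along $\hat p$. Both are homoclinic to the orbit of $\hat p$, with the same phases. So their codes differ only in a finite block. Let $v\ne v'$ be these blocks, extended by long common margins.

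If a code of $\hat y$ shows $v$ in this position, then $\hat y$ is close to $\hat z$. So $y\in W^u_r(\hat x)$ for some $\hat x$ close to $\hat p$. The point $\varphi(y)\in W^u_r(\hat x)$ has a full orbit close to $\Lambda$, which merges with that of $y$ after $n$ steps. By expansivity, this orbit is coded by the same sequence with $v$ replaced by $v'$. The same holds with $v$ and $v'$ interchanged. Thus exchanging the two blocks in the past of a code does not change the point of $\Lambda$ at time $0$.

For each point of $\Lambda$, take the lexicographically least past among the codes of its prehistories. It avoids the larger of $v,v'$, read backwards. So $W^s_r(x)\cap\Lambda$ is covered by the natural covers of a proper subshift. The pressure of a H\"older potential on a proper subshift is strictly smaller. Hence $\beta^s(x)<t_1$. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{dim}.}
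The first claim follows from Theorems \ref{int} and \ref{ov}. Stable manifolds depend only on forward orbits and have codimension one. As for surface diffeomorphisms, bounded distortion shows that the projection along them onto $W^u_r(\hat x)\cap\Lambda$ is Lipschitz. Every fibre meets $\Lambda$ in dimension $\delta^s=\min\{1,t_1\}$. The slicing inequality \cite[2.10.25]{Fe} gives $\dim_H\Lambda\ge\delta^u+\delta^s$.

Conversely, $\Lambda$ lies within distance $O(\vp)$ of $\vp^{-\delta^u-o(1)}$ stable slices, by the local product structure. Each slice is covered by $\vp^{-\delta^s-o(1)}$ balls of radius $\vp$, uniformly. So $\overline{\dim}_B\Lambda\le\delta^u+\delta^s$. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{att}.}
Here $\delta^u=1$. By Corollary \ref{dim}, we may assume that there is an exact overlap at a periodic point $p$. The global unstable manifold of $\hat p$ is an immersed analytic curve in $\Lambda$, of infinite length in both directions. Let $\sigma:\R\to M$ parametrise it by arc length.

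The overlap gives $a\ne b$ with $\sigma(a+\tau)=\sigma(b\pm\tau)$ for small $\tau$. Since the curve is analytic, this holds for all $\tau$. The minus sign would give $\sigma'((a+b)/2)=0$, which is impossible. So $\sigma$ is periodic. The unstable manifolds of the orbit of $\hat p$ are thus finitely many closed curves. Their union is dense in $\Lambda$, and hence equals $\Lambda$. \hfill$\Box$

\section{Two examples}

Let $I_1,\dots,I_m\subset(0,1)$, $m\ge2$, be disjoint closed intervals of length $1/b$. Let $\psi_i$ be the increasing affine map which sends $I_i$ onto $[0,1]$. In both examples, $\Lambda$ is the set of points with a bounded full orbit.

\medskip
\noindent\textbf{Example 1.}
Let $g_1,\dots,g_m$ be analytic contractions of a compact interval into its interior, without critical points. Put $f(x,y)=(\psi_i(x),g_i(y))$ for $x\in I_i$. The stable slices are pieces of the attractor of $(g_i)$, and $f$ is integrable with $Y=y$. If two distinct words of equal length give the same composition, then $f$ has exact overlaps. So the exceptional case of our theorems does occur. Theorem \ref{int} shows that every dimension drop comes from a transverse structure of this kind.

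\medskip
\noindent\textbf{Example 2.}
Let $0<\lambda<1$, let $\phi$ be analytic on $\bigcup I_i$, and put
\[
f(x,y)=(\psi_i(x),\lambda y+\phi(x)),\qquad x\in I_i .
\]
Then $t_1=\log m/\log(1/\lambda)$. We claim that $\delta^s\equiv\min\{1,t_1\}$, unless there are an analytic function $U$ on $[0,1]$ and constants $a_i$ with
\begin{equation}\label{cob}
\phi=U\circ\psi_i-\lambda U+a_i\quad\text{on }I_i,\qquad 1\le i\le m .
\end{equation}
Indeed, let $p$ be the fixed point over $I_1$, with unstable leaf $y=U(x)$. Let $y=U(x)+V(x)$ be any other leaf. Its images $U+\lambda^kV\circ\psi_1^{-k}$ tend to $U$. An exact overlap at $p$ has the form $\varphi(x,y)=(x+\tau,y+\kappa(x))$ with $\tau\ne0$. It preserves $U$ and these images for large $k$. So $V$ has the arbitrarily small periods $b^{-k}\tau$, and is constant. Applying this to the $m$ images of $U$ gives \eqref{cob}.

For instance, take $\phi(x)=1/(2-x)$. For each $i$, \eqref{cob} would give
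\[
U'=\sum_{k\ge1}\lambda^{k-1}b^{-k}\,\phi'\circ\psi_i^{-k}.
\]
The right side is meromorphic in the plane, and its least pole $\psi_i(2)$ depends on $i$. So \eqref{cob} fails. For every $\lambda$ and every position of the intervals, we conclude that
\[
\dim_H\Lambda=\frac{\log m}{\log b}+\min\Big\{1,\frac{\log m}{\log(1/\lambda)}\Big\}.
\]

\end{document}
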